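\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Internal bores and gravity currents as connecting orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady fronts of two ideal fluids in a horizontal channel. We prove that a monotone bore exists if and only if the upstream depth of the heavy layer exceeds an explicit critical value, and that it is unique up to translations. Near the critical depth the bores overhang by an arbitrarily large distance. We also construct the gravity current of von K\'arm\'an and Benjamin, whose free surface meets the wall at $60^\circ$. All these flows are minimal heteroclinic orbits of a nonsmooth double well potential on $L^2(0,1)$.
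\end{abstract}

\maketitle

\section{Introduction and Statements}

A solution of an elliptic problem in a strip can be read as a curve in the space of functions on the cross section. Smyrnelis \cite{smy} showed that solutions joining two ground states of the cross section can be found in this way, by minimizing a renormalized action in a Hilbert space. His theorem requires no smoothness of the potential, so it can be used when there is a free boundary. We apply it here to two classical problems of hydrodynamics.

Two incompressible, inviscid fluids flow irrotationally under gravity in the channel $\Sigma=\R\times(0,1)$. The lower one has density $a^2$ and the upper one density $b^2$, normalized by $a+b=1$. In the frame of the front, both fluids move with speed $1$ far upstream, where the lower layer has depth $\lambda$. A \emph{bore} is a steady flow that tends to a different laminar flow downstream. The conservation laws then force the gravity constant to be $1/(a-b)$ and the downstream depth to be $a$ (cf. \cite{ben2,at,cww1}). Let $\psi$ be the stream function multiplied by the square root of the density, and let $\psi_1,\psi_2$ be its restrictions to the lower and the upper fluid. If $\Gamma$ is the interface, the Euler equations become
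\begin{equation}\label{pb}
\begin{gathered}
\Delta\psi=0\ \text{ in }\Sigma\setminus\Gamma,\qquad \psi(x,0)=-m_1,\qquad \psi(x,1)=m_2,\\
\psi=0\quad\text{and}\quad|\nabla\psi_1|^2-|\nabla\psi_2|^2=Q(y)\ \text{ on }\Gamma,
\end{gathered}
\end{equation}
where
\[
m_1=a\lambda,\qquad m_2=b(1-\lambda),\qquad Q(y)=2(y_0-y),\qquad y_0=\lambda+a-\tfrac12 .
\]
We take $a\in[\frac12,1)$ and $\lambda\in(0,1]$, with $\lambda\neq a$. The value $a=\frac12$ is the Boussinesq limit. When $\lambda=1$ the upper fluid is at rest, and the front is called a \emph{gravity current}.

Let $e_h$ be the function on $[0,1]$ with boundary values $-m_1$ and $m_2$ that vanishes at $h$ and is affine on each side of $h$. We set
\[
h_-=\min(\lambda,a),\qquad h_+=\max(\lambda,a),\qquad e^\pm=e_{h_\pm},
\]
so that $e^+\le e^-$. Since \eqref{pb} is invariant under $x\mapsto-x$, we may always ask that
\begin{equation}\label{bc}
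\psi(x,\cdot)\to e^\pm\ \text{ uniformly as }x\to\pm\infty .
\end{equation}

Bores with $\lambda$ close to $a$ were constructed by Amick and Turner \cite{at} and by Mielke \cite{mie}. Chen, Walsh and Wheeler \cite{cww1} continued them to global branches of solutions whose interface is a graph over $x$. In \cite{cww2} they proved that, for $a>\frac12$, the slope becomes unbounded along the branch of elevation bores ($\lambda<a$). They also proved an alternative for the depression bores ($\lambda>a$): either the slope becomes unbounded, or the branch tends to a gravity current, whose contact angle they determined. To our knowledge, three questions were left open:
\begin{itemize}
\item For which depths $\lambda$ does a bore exist?
\item Do the overhanging bores computed by Dias and Vanden-Broeck \cite{dvb} exist?
\item Does the gravity current described by von K\'arm\'an \cite{vk} and Benjamin \cite{ben1} exist?
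\end{itemize}
We answer the first question for monotone bores, and we answer the other two affirmatively. Overhanging steady waves had been constructed for a single fluid with constant vorticity \cite{hw,ddmw}.

\subsection{The effective potential}
We use the following form of \cite[Theorem 1.1]{smy}.

\begin{theorem}[Smyrnelis]\label{th0}
Let $\mathcal H$ be a Hilbert space and let $\W:\mathcal H\to[0,\infty]$ be weakly lower semicontinuous. Assume that $\W$ has exactly two zeros $e^\pm$, that it is bounded on the segment joining them, and that $\liminf_{\|v\|\to\infty}\W(v)>0$. Then the action
\[
\J(V)=\int_\R\big[\|V'(x)\|^2+\W(V(x))\big]\dd x
\]
has a finite minimum, which is attained, in the class $\mathcal A$ of all $V\in H^1_{\rm loc}(\R;\mathcal H)$ with $V(x)\rightharpoonup e^\pm$ as $x\to\pm\infty$.
\end{theorem}

We take $\mathcal H=L^2(0,1)$. Writing $Q_\pm=\max(\pm Q,0)$, we define
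\[
f(y,s)=Q_+(y)\mathbf 1_{\{s<0\}}+Q_-(y)\mathbf 1_{\{s>0\}},\qquad
J(v)=\int_0^1\big[v'^2+f(y,v)\big]\dd y
\]
for $v\in H^1(0,1)$ with $v(0)=-m_1$ and $v(1)=m_2$. For all other $v$ we put $J(v)=+\infty$. This is the cross section of the functional of Alt, Caffarelli and Friedman \cite{ac,acf}; see \cite{al} for its use for water waves. Up to a constant factor and an additive constant, $S(h):=J(e_h)$ is Benjamin's flow force of the laminar flow $e_h$. A direct computation gives
\begin{equation}\label{S}
S(h)-S(\lambda)=\frac{(h-\lambda)^2(h-a)^2}{h(1-h)}\ge0 .
\end{equation}
Thus the two end states of the front are the two wells of $S$. The \emph{effective potential} is $\W=J-S(\lambda)$.

The only obstruction to Theorem \ref{th0} comes from profiles that vanish on an interval $[h_1,h_2]$ containing $y_0$. They describe a dead zone, in which heavy fluid at rest lies on light fluid at rest. For $a>\frac12$ and $0<\lambda<\frac12$, the least value of $\W$ on such profiles with $[h_1,h_2]\subset[\lambda,a]$ is
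\[
d(\lambda)=\min_{\lambda\le h_1\le y_0\le h_2\le a}G(\lambda,h_1,h_2),
\]
where
\[
G=\frac{m_1^2}{h_1}+\frac{m_2^2}{1-h_2}-(y_0-h_1)^2-(h_2-y_0)^2-a^2\lambda-b^2(1-\lambda)+\big(a-\tfrac12\big)^2 .
\]
We show in Lemma \ref{l1} that $d$ has exactly one zero $\lambda_c$ in $(0,\frac12)$. For $a=\frac12$ we set $\lambda_c=0$.

\subsection{First application: internal bores}
Let $\lambda<1$. A \emph{monotone bore} is a solution $\psi\in C(\overline\Sigma)$ of \eqref{pb} and \eqref{bc} with the following properties:
\begin{itemize}
\item The interface is $\Gamma=\{\psi=0\}=\{x=X(y),\ h_-<y<h_+\}$, with $X$ smooth.
\item The functions $\psi_1<0$ and $\psi_2>0$ are smooth up to $\Gamma$ and up to the walls.
\item $\psi_x<0$ in $\Sigma$, including both sides of $\Gamma$, and $\psi_x\in L^2(\Sigma)$.
\end{itemize}
The last integrability condition follows from the sign of $\psi_x$ when the velocity is bounded. The function $X$ need not be monotone, so the interface may overhang.

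\begin{theorem}\label{th1}
Let $a\in[\frac12,1)$ and $\lambda\in(0,1)\setminus\{a\}$.
\begin{itemize}
\item[(i)] A monotone bore exists if and only if $\lambda>\lambda_c$.
\item[(ii)] It is unique up to translations in $x$, and it minimizes $\J$ in $\mathcal A$.
\item[(iii)] If $a>\frac12$, there are fixed heights $y_1<y_2$ such that
\[
X(y_1)-X(y_2)\to+\infty\quad\text{as }\lambda\downarrow\lambda_c .
\]
In particular, the bores overhang for all $\lambda>\lambda_c$ close to $\lambda_c$.
\end{itemize}
\end{theorem}

The proof of (iii) identifies the limit of the family. A long tongue of heavy fluid rests on a long tongue of light fluid, and both are asymptotically stagnant.

\subsection{Second application: gravity currents}
For $\lambda=1$ the end states are $e^+(y)=-a(1-y)$, which fills the channel, and $e^-(y)=\min(y-a,0)$.

\begin{theorem}\label{th2}
Let $a\in[\frac12,1)$ and $\lambda=1$. There exist a smooth function $X:(a,1)\to\R$, with $X(a^+)=-\infty$ and $X(1^-)=0$, and a continuous solution $\psi\le0$ of \eqref{pb} and \eqref{bc}, such that
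\[
\{\psi=0\}\cap\Sigma=\{x\le X(y),\ a<y<1\}.
\]
The function $\psi_1$ is smooth up to $\Gamma=\{x=X(y)\}$, where $|\nabla\psi_1|^2=2(a+\frac12-y)$. Moreover,
\[
\lim_{y\uparrow1}\frac{X(y)}{1-y}=
\begin{cases}-1/\sqrt3&\text{if }a=\frac12,\\-\infty&\text{if }a>\frac12.\end{cases}
\]
Thus $\Gamma$ meets the wall at $60^\circ$ if $a=\frac12$, and tangentially if $a>\frac12$.
\end{theorem}

The case $a=\frac12$ is Benjamin's energy conserving current \cite{ben1}. In dimensional terms, a cavity advances with speed $\frac12\sqrt{gH}$ into a channel of height $H$ and leaves behind a stream of depth $H/2$. The angle is the one predicted in \cite{vk}.

\subsection{Other possible applications}
We do not prove that the depression bores and the gravity currents are graphs over $x$, and we say nothing about nonmonotone fronts. The method should also apply to several layers and to continuous stratification, whenever two conjugate flows are the only minimizers of the cross-sectional energy.

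\section{Properties of the effective potential}

For $0<h_1\le h_2<1$, let $v_{h_1,h_2}$ be the profile that vanishes on $[h_1,h_2]$, is affine on the two remaining intervals, and has boundary values $-m_1$ and $m_2$. Then $J(v_{h_1,h_2})=F_1(h_1)+F_2(h_2)$ and $S=F_1+F_2$, where
\[
F_1(h)=\frac{m_1^2}{h}+\int_0^hQ_+,\qquad F_2(h)=\frac{m_2^2}{1-h}+\int_h^1Q_- .
\]
If $\lambda\le h_1\le y_0\le h_2$, then $\W(v_{h_1,h_2})=G(\lambda,h_1,h_2)$.

The function $f$ is bounded, and lower semicontinuous in $s$. Hence the sublevel sets of $J$ are compact in $L^2(0,1)$, and $J$ is bounded on the segment $[e^-,e^+]$. Therefore Theorem \ref{th0} applies as soon as $e^\pm$ are the only minimizers of $J$.

\begin{lemma}\label{l1}
If $a>\frac12$, then $d$ has a unique zero $\lambda_c\in(0,\frac12)$. Moreover, for $a\in[\frac12,1)$:
\begin{itemize}
\item[(i)] If $\lambda_c<\lambda\le1$, the minimizers of $J$ are exactly $e^-$ and $e^+$.
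\item[(ii)] If $0<\lambda\le\lambda_c$, then $J$ has a minimizer $v_{h_1,h_2}$ with $\lambda<h_1<y_0<h_2<a$.
\item[(iii)] If $\lambda=\lambda_c>0$, the minimizers are $e^-$, $e^+$ and exactly one profile as in (ii).
\end{itemize}
\end{lemma}

\begin{proof}
Since $f(y,0)=0\le f$, a minimizer vanishes between its first and its last zero, and it is affine elsewhere. If $\lambda=1$ it is therefore some $e_h$ with $0<h\le1$, and (i) follows from \eqref{S}. From now on let $\lambda<1$. By \eqref{S}, the only possible minimizers with $h_1=h_2$ are $e^\pm$.

Suppose that $v_{h_1,h_2}$ is a minimizer with $h_1<h_2$, and set $\alpha=m_1/h_1$ and $\beta=m_2/(1-h_2)$. Then $h_i$ is a local minimum of $F_i$. The first and second order conditions read
\begin{equation}\label{crit}
\alpha^2=2(y_0-h_1),\qquad\beta^2=2(h_2-y_0),\qquad h_1\le\alpha^2,\qquad1-h_2\le\beta^2 .
\end{equation}
It follows that $S'(h_1)=F_2'(h_1)>0$ and $S'(h_2)=F_1'(h_2)<0$. By \eqref{S}, the function $S$ decreases on $(0,h_-)$ and increases on $(h_+,1)$. Hence
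\[
h_-<h_1<y_0<h_2<h_+ ,
\]
which forces $a>\frac12$ and $\lambda<\frac12$. There is at most one such minimizer, because $F_1'$ is strictly concave on $(0,y_0)$ and $F_2'$ is strictly convex on $(y_0,1)$.

Now let $a>\frac12$ and $\lambda<\frac12$. We have shown that $\min J=S(\lambda)+\min(d(\lambda),0)$. Since $S(y_0)>S(\lambda)$, a minimizer with $h_1<h_2$ exists if and only if $d(\lambda)\le0$. In that case $m_2^2\le\beta^2<1-2\lambda$, so $d>0$ near $\frac12$. On the other hand,
\[
d(\lambda)\le F_1(\lambda)-F_1(a)=a\lambda(a-\lambda)-\big(a-\tfrac12\big)^2<0
\]
near $0$. The function $d$ is continuous. It thus remains to prove that, if $d(\lambda)\le0$, then $d(\lambda')<d(\lambda)$ for all $\lambda'$ slightly smaller than $\lambda$. At the minimizer, \eqref{crit} gives
\[
\partial_\lambda G=(\beta-b)^2-(a-\alpha)^2,\qquad\text{with }\alpha<a,\quad\beta>b .
\]
So it suffices to show that $\alpha+\beta>1$.

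Suppose that $\alpha+\beta\le1$. By \eqref{crit},
\[
1=h_1+(h_2-h_1)+(1-h_2)\le\tfrac32(\alpha^2+\beta^2).
\]
Hence either $\alpha<\frac14$ and $\beta>\frac34$, or $\beta<\frac14$.

In the first case we rewrite $\beta(1-h_2)=b(1-\lambda)$ as
\[
(1-\beta)(\beta^2+\beta-1+2y_0)=2a\lambda .
\]
The left side exceeds $5\alpha/16$. The right side equals $2\alpha h_1\le2\alpha^3<\alpha/8$, a contradiction.

In the second case $b<1-h_2\le\beta^2<\beta/4$, so $\beta-b>3b$. Also
\[
a^2-\alpha^2=b^2+2(h_1-\lambda)=b^2+\frac{2h_1(a-\alpha)}{a}\le b^2+\frac{2\alpha^2(a-\alpha)}{a},
\]
that is, $(a-\alpha)^2(a+2\alpha)\le ab^2$. Thus $a-\alpha\le b<\beta-b$, which contradicts $\alpha+\beta\le1$.
\end{proof}

\section{Properties of the minimal orbit}

In this section $\lambda_c<\lambda\le1$. We identify an orbit $V$ with the function $\psi(x,y)=[V(x)](y)$, and we write
\[
\LL[\psi](x)=\|\psi_x(x,\cdot)\|^2+\W(\psi(x,\cdot))\ge0 .
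\]
A minimizer of $\J$ is a local minimizer of $\int(|\nabla\psi|^2+f(y,\psi))$. We collect the facts that we need about such local minimizers.

\smallskip
\noindent(R1) If $h$ is harmonic in a disc $B_\rho\subset\Sigma$ and equals $\psi$ on $\partial B_\rho$, then
\begin{equation}\label{harm}
\int_{B_\rho}|\nabla(\psi-h)|^2\le\pi\rho^2\sup_{B_\rho}|Q| .
\end{equation}
By Morrey's lemma, bounded local minimizers are locally H\"older continuous, with uniform estimates. They are harmonic where $\psi\neq0$. Since $f$ is monotone in $s$, they are superharmonic in $\{Q>0\}$ and subharmonic in $\{Q<0\}$.

\smallskip
\noindent(R2) In $\{Q>0\}$, the function $\psi$ is harmonic in the interior of $\{\psi\ge0\}$. The set $\partial\{\psi<0\}$ is locally a smooth curve, with $\{\psi<0\}$ on one side. The function $\psi$ is smooth up to this curve from each side, and $|\nabla\psi_1|^2-|\nabla\psi_2|^2=Q$ on it. This is the planar regularity theorem of \cite{acf}, combined with the higher regularity results of \cite{caf,dfs1,dfs2,kns}.

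\smallskip
\noindent(R3) If $Q\ge q>0$ on $B_\rho(z)\subset\Sigma$ and $z\in\overline{\{\psi<0\}}$, then $\sup_{B_\rho(z)}(-\psi)\ge c\sqrt q\,\rho$, with a universal constant $c>0$ \cite{acf}.

In $\{Q<0\}$, statements (R2) and (R3) hold with the two phases exchanged.

\smallskip
\noindent(R4) Let $P$ be a point where $Q=0$, and let $k=\frac32$. Alternatively, let $P$ be a point of the upper wall where $Q>0$, and let $k=1$. Wall points are considered only for $\lambda=1$, and we then extend $\psi$ by zero above the wall. Comparison with the $k$-homogeneous extension of $\psi|_{\partial B_r(P)}$ gives Weiss's inequality \cite{wei,vw}:
\begin{multline*}
\frac{\dd}{\dd r}\Big[r^{-2k}\int_{B_r(P)}\big(|\nabla\psi|^2+f\big)-kr^{-2k-1}\int_{\partial B_r(P)}\psi^2\Big]\\
\ge r^{-2k}\int_{\partial B_r(P)}\Big(\partial_r\psi-\frac kr\psi\Big)^2-C .
\end{multline*}
Consequently, if $|\psi|\le Cr^k$ on $B_r(P)$ for small $r$, every limit of $r^{-k}\psi(P+r\,\cdot)$ as $r\to0$ is homogeneous of degree $k$.

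\begin{lemma}\label{l2}
The action $\J$ has a minimizer $\psi\in\mathcal A$ that satisfies \eqref{bc}, $e^+\le\psi\le e^-$ and $\psi_x\le0$.
\end{lemma}

\begin{proof}
Theorem \ref{th0} gives a minimizer $\psi$. Its action is finite, so every distant unit interval contains a point where $\W(\psi(x,\cdot))\le1$, and the oscillation of the orbit on that interval is small. Since $\{\W\le1\}$ is compact, the limits at $\pm\infty$ are strong in $L^2(0,1)$.

We use the cut and paste identity familiar from Aubry--Mather theory:
\begin{equation}\label{lat}
\LL[\max(\psi,\varphi)]+\LL[\min(\psi,\varphi)]=\LL[\psi]+\LL[\varphi].
\end{equation}
As $\LL[e^\pm]=0$, truncation by $e^\pm$ does not increase the action. We may therefore assume $e^+\le\psi\le e^-$. These bounds and (R1) make $\psi$ uniformly continuous, and \eqref{bc} follows.

By \eqref{lat}, the maximum of finitely many translates of $\psi$ is a minimizer. The function $\sup_{\tau\ge0}\psi(x+\tau,y)$ is an increasing limit of such maxima. It satisfies \eqref{bc} and is nonincreasing in $x$. By lower semicontinuity it is a minimizer.
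\end{proof}

Fix such a minimizer. The set $\{\psi<0\}$ is invariant under translations to the right, contains $\{y<h_-\}$, and lies in $\{y<h_+\}$. By \eqref{bc} it is connected. The maximum principle then gives $\psi_x<0$ in $\{\psi<0\}$. If $\lambda<1$, the same holds in $\{\psi>0\}$.

We record a consequence: \emph{a smooth piece of free boundary has no horizontal tangent}. Indeed, at a point with horizontal tangent $\psi_x$ vanishes on both sides. Differentiating the jump condition along the curve gives
\[
\psi_{1,y}\,\psi_{1,xy}=\psi_{2,y}\,\psi_{2,xy}.
\]
By Hopf's lemma, applied to $\psi_i$ and to $\psi_{i,x}$, the left side is positive unless $\psi_1\equiv0$ nearby. The right side is negative unless $\psi_2\equiv0$ nearby. At most one of the two vanishes identically, so this is a contradiction.

Next, let $\lambda<1$ and consider the open set $O=(\Sigma\cap\{y<y_0\})\setminus\overline{\{\psi<0\}}$. It lies in $\{y>h_-\}$ and is invariant under translations to the left. In $O$ the function $\psi$ is harmonic and nonnegative, and it is positive far to the left on each horizontal line. Hence
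\begin{equation}\label{pos}
\psi>0\quad\text{in }O .
\end{equation}
The symmetric statement holds in $\{y>y_0\}$. So, away from the level $y=y_0$, the zero set of $\psi$ is a smooth curve separating the two signs. At that level $Q$ changes sign, and (R2) does not apply. The next lemma excludes a double stagnation point there; compare \cite{cww2}, where this is done for interfaces that are graphs over $x$.

\begin{lemma}\label{l3}
Let $\lambda<1$ and $P=(x_0,y_0)\in\Sigma$, with $\psi(P)=0$. Near $P$, the zero set of $\psi$ is a smooth curve separating the two signs, $\psi$ is smooth up to it from both sides, and the jump condition in \eqref{pb} holds.
\end{lemma}

\begin{proof}
\emph{Step 1: differentiability.} For discs centered on the line $y=y_0$, the right side of \eqref{harm} is at most $C\rho^3$. Campanato's iteration therefore gives, at every point $P'$ of this line, an affine function $\ell$ with
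\begin{equation}\label{camp}
\frac1{r^2}\int_{B_r(P')}|\nabla\psi-\nabla\ell|^2\le Cr,\qquad\sup_{B_r(P')}|\psi-\ell|\le Cr^{3/2}
\end{equation}
for small $r$, uniformly in $P'$. The second bound follows from the first by (R1), applied to $r^{-3/2}(\psi-\ell)(P'+r\,\cdot)$. Let $p$ be the gradient of $\ell$ for $P'=P$.

\emph{Step 2: $p\ne0$.} Suppose that $p=0$, and let $u$ be a locally uniform limit of $r^{-3/2}\psi(P+r\,\cdot)$. By (R4), $u$ is homogeneous of degree $\frac32$. It is nonincreasing in $x$, and harmonic where it is nonzero. It is subharmonic in the upper half plane and superharmonic in the lower one. By \eqref{camp} it is differentiable at the points of the horizontal axis.

Each component of $\{u\neq0\}$ is a sector of opening $2\pi/3$, and the normal derivative of $u$ on its sides is nonzero. A negative sector is invariant under translations to the right, so its closure contains the positive horizontal axis. Its counterclockwise side thus lies in the closed upper half plane. There $u$ cannot have a local maximum with a nonzero one-sided derivative. Hence a positive sector begins along that side.

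Symmetrically, the counterclockwise side of a positive sector lies in the closed lower half plane, and a negative sector begins along it. If $u\not\equiv0$, the plane is then divided into three sectors with cyclically alternating signs, which is impossible. So $u\equiv0$, and $\psi=o(r^{3/2})$ on $B_r(P)$.

Consider the closed sector with vertex $P$ and opening $5\pi/6$ that points downwards. By (R3), its points close to $P$, other than $P$ itself, do not belong to $\overline{\{\psi<0\}}$. By \eqref{pos}, $\psi$ is positive and harmonic there. Comparison with the harmonic function of degree $6/5$ in this sector gives $\psi\ge cr^{6/5}$ on its axis. This contradicts $\psi=o(r^{3/2})$.

\emph{Step 3: $\nabla\psi$ is uniformly close to $p$.} Let $r_0$ be small, let $z\in B_{r_0}(P)$, and let $q$ be the value of $Q$ at $z$, so that $|q|\le2r_0$. For $\xi$ close to $p$ set $\mu=1+q/|\xi|^2$. Define $u_\xi=\psi$ where $\psi\ge0$, and $u_\xi=\psi/\sqrt\mu$ where $\psi<0$. Let $\kappa(s)$ be $1$ for $s>0$, $\mu$ for $s<0$, and $\min(1,\mu)$ for $s=0$. On $B_r(z)$ we have
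\[
|\nabla\psi|^2+f(y,\psi)=\kappa(u_\xi)|\nabla u_\xi-\xi|^2+2\kappa(u_\xi)\nabla u_\xi\cdot\xi+\text{const}+O(r).
\]
The second term on the right is a divergence, and $|\kappa-1|\le Cr_0$. Let $E(r,\xi)$ be the mean of $|\nabla u_\xi-\xi|^2$ over $B_r(z)$, and let $h$ be the harmonic function equal to $u_\xi$ on $\partial B_r(z)$. Minimality gives
\[
r^{-2}\int_{B_r(z)}|\nabla(u_\xi-h)|^2\le Cr_0E(r,\xi)+Cr .
\]
Set $\xi'=\nabla h(z)$. Then $|\xi'-\xi|^2\le E(r,\xi)$ and $|\nabla u_{\xi'}-\nabla u_\xi|\le Cr_0|\xi'-\xi||\nabla u_\xi|$. As long as $E(r,\xi)$ is small, it follows that
\[
E(\theta r,\xi')\le C(\theta^2+r_0\theta^{-2})E(r,\xi)+C\theta^{-2}r .
\]
Choose $\theta\le\frac18$, and then $r_0$, so that the first coefficient is at most $\frac18$. By \eqref{camp}, $E(r_0,p)\le Cr_0$. Iterating, we obtain vectors $\xi_j$ with $E(\theta^jr_0,\xi_j)\le C4^{-j}r_0$ and $|\xi_j-p|\le C\sqrt{r_0}$. Therefore $|\nabla\psi-p|\le C\sqrt{r_0}$ almost everywhere in $B_{r_0}(P)$.

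\emph{Step 4: smoothness.} We use the partial hodograph transform, as in \cite{kns}. Take orthogonal coordinates $(s,t)$ with the $t$-axis along $p$. By Step 3, the level sets of $\psi$ are graphs $t=H(s,w)$, where $w$ is the value of $\psi$. The function $H$ is Lipschitz, and $H_w$ is bounded away from zero. It is a critical point of
\[
\iint\Big[\frac{1+H_s^2}{H_w}+\mathbf 1_{\{w<0\}}\,Q\big(y(s,H)\big)H_w\Big]\dd s\,\dd w .
\]
The integrand is smooth in $(s,H,\nabla H)$ and uniformly convex in $\nabla H$ on the relevant range. It depends on $w$ only through its sign. Difference quotients in $s$, the De Giorgi--Nash theorem and the Schauder estimates for transmission problems show that $H$ is smooth up to $\{w=0\}$ from both sides. The transmission condition on this line is the jump condition in \eqref{pb}.
\end{proof}

\section{Proof of Theorem \ref{th1}}

\begin{proof}[Existence for $\lambda>\lambda_c$]
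Let $\psi$ be given by Lemma \ref{l2}. By (R2), \eqref{pos} and Lemma \ref{l3}, its zero set $\Gamma$ is a smooth curve separating the two signs, and \eqref{pb} holds. The curve lies in $\{h_-\le y\le h_+\}$ and has no horizontal tangent, so it lies in $\{h_-<y<h_+\}$. By monotonicity and \eqref{bc}, it crosses each horizontal line of this strip exactly once. Hence it is the graph of a smooth function $X$.

Hopf's lemma gives $\nabla\psi_i\neq0$ on $\Gamma$, so $\psi_x<0$ on both sides of $\Gamma$. Finally, $\psi_x\in L^2(\Sigma)$ because the action is finite.
\end{proof}

Nonexistence and uniqueness both rest on the conservation of the flow force across curved sections. The resulting identity is a form of the Weierstrass field argument; see \cite{aac} for a related use of monotonicity.

\begin{lemma}\label{l4}
Let $\psi$ be a monotone bore, for any $\lambda\in(0,1)\setminus\{a\}$. Let $v$ be a Lipschitz profile with $e^+<v<e^-$ in $(0,1)$. Assume that $v$ is smooth near $0$ and $1$, and that its derivatives at these points lie strictly between those of $e^\pm$. Define $\tau$ by $\psi(\tau(y),y)=v(y)$. Then
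\begin{equation}\label{cal}
J(v)-S(\lambda)=\int_0^1\psi_x(\tau(y),y)^2\,\big(1+\tau'(y)^2\big)\,\dd y .
\end{equation}
Where $v=0$, the trace of $\psi_x$ is taken from a side of $\Gamma$ on which $f=0$.
\end{lemma}

\begin{proof}
Since $\psi_x<0$, the function $\tau$ is well defined and locally Lipschitz. By Hopf's lemma, $\psi_{xy}\neq0$ on the walls. The implicit function theorem, applied to $(\psi-v)/y$ and to $(\psi-v)/(1-y)$, shows that $\tau$ is smooth up to $0$ and $1$.

The field
\[
T=\big(\psi_y^2-\psi_x^2+f(y,\psi),\,-2\psi_x\psi_y\big)
\]
is divergence free in each fluid and tangent to the walls. On $\Gamma$, with unit normal $n$, we have $T\cdot n=(f-|\nabla\psi|^2)n_1$. By \eqref{pb} this takes the same value on both sides. Hence the flux $\F$ of $T$ is the same through all Lipschitz curves $x=\tau(y)$. Using $v'=\psi_y+\tau'\psi_x$, we find
\[
\F=\int_0^1(T_1-\tau'T_2)\,\dd y=J(v)-\int_0^1\psi_x^2(1+\tau'^2)\,\dd y .
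\]
It remains to identify $\F$. Taking $v=e_h$ and letting $h\to\lambda$ gives $\F\le S(\lambda)$. Next take $v=\psi(x_j,\cdot)$, where $x_j\to\infty$ and $\|\psi_x(x_j,\cdot)\|\to0$. The lower semicontinuity of $J$ gives $\F\ge J(e^+)=S(\lambda)$.
\end{proof}

\begin{proof}[Nonexistence for $\lambda\le\lambda_c$]
The profile in Lemma \ref{l1}(ii) is admissible in Lemma \ref{l4}, and it satisfies $J(v)\le S(\lambda)$. The right side of \eqref{cal} is positive, so no monotone bore can exist.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\psi$ and $\varphi$ be monotone bores. Define $\tau(x,y)$ by $\varphi(x,y)=\psi(\tau(x,y),y)$, and set $w(x,y)=\psi_x(\tau(x,y),y)^2$. We apply \eqref{cal} to the profile $v=\varphi(x,\cdot)$ twice, once with the bore $\varphi$ and once with the bore $\psi$. Integrating in $x$ gives
\[
\|\varphi_x\|_{L^2(\Sigma)}^2=\int_\Sigma w\,\tau_x^2=\int_\Sigma w\,(1+\tau_y^2).
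\]
For each $y$, the map $\tau(\cdot,y)$ is an increasing bijection of $\R$. Therefore
\[
\|\psi_x\|_{L^2(\Sigma)}^2=\int_\Sigma w\,\tau_x\le\Big(\int_\Sigma w\Big)^{1/2}\Big(\int_\Sigma w\,\tau_x^2\Big)^{1/2}\le\|\varphi_x\|_{L^2(\Sigma)}^2 .
\]
Exchanging $\psi$ and $\varphi$ shows that equality holds throughout. Thus $\tau_y=0$ and $\tau_x=1$, so $\varphi$ is a translate of $\psi$. In particular, every monotone bore is a translate of the minimizer constructed above.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $v=v_{h_1,h_2}$ be the third minimizer of $J$ at $\lambda=\lambda_c$. Let $\lambda_j\downarrow\lambda_c$, and let $\psi^j$ be the corresponding bores. Denote by $v^j$ the profile with the same $h_1,h_2$ and with the boundary values belonging to $\lambda_j$. Then $\omega_j:=\W(v^j)\to0$, and for large $j$ the profile $v^j$ lies strictly between the end states of $\psi^j$. Here and below, $\W$, $\LL$ and $\J$ refer to the relevant value of $\lambda$.

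Fix $y_*\in(0,\lambda_c)$, and translate $\psi^j$ so that $\psi^j(0,y_*)=v^j(y_*)$. By (R1), a subsequence converges locally uniformly to a function $\psi$. We claim that $\psi\equiv v$.

Let $w^j(x,y)$ be the median of the three numbers $\psi^j(x+1,y)$, $v^j(y)$ and $\psi^j(x-1,y)$. This orbit belongs to $\mathcal A$; it is obtained by inserting a piece of the profile $v^j$ into $\psi^j$. Set
\[
A=\LL[\max(\psi^j,v^j)],\qquad B=\LL[\min(\psi^j,v^j)].
\]
Both functions are nonnegative, and \eqref{lat} gives
\[
A+B=\LL[\psi^j]+\omega_j,\qquad\LL[w^j](x)=A(x+1)+B(x-1)-\omega_j .
\]
Integrate the second identity over $(-R,R)$. Use the first one on $(-R+1,R-1)$, and use $A,B\le\LL[\psi^j]+\omega_j$ on the two remaining intervals. Letting $R\to\infty$, we obtain
\[
\J(w^j)\le\J(\psi^j)+2\omega_j .
\]
In the strip $\Sigma_*=\{0<y<\lambda_c\}$ the function $w^j$ is negative. Harmonic replacement in a disc of $\Sigma_*$ leaves $f$ unchanged, so it can lower the Dirichlet integral of $w^j$ by at most $2\omega_j$. Hence the limit $w$ of $w^j$ is harmonic in $\Sigma_*$. So is $\psi$.

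Suppose that $\psi_x\not\equiv0$ in $\Sigma_*$. Then $\psi_x<0$ there, so $w=v$ near $(0,y_*)$. By unique continuation, $w=v$ in $\Sigma_*$. This means that $\psi(x+1,y)\le v(y)\le\psi(x-1,y)$ for all $x$, so $\psi=v$ in $\Sigma_*$, a contradiction. Therefore $\psi$ is an affine function of $y$ in $\Sigma_*$. It agrees with $v$ at $0$ and at $y_*$, so $\psi=v$ in $\Sigma_*$.

The actions $\J(\psi^j)$ are bounded, by comparison with the segment joining the end states. By Fatou's lemma $\psi$ has finite action. Its monotone limits at $\pm\infty$ are thus minimizers of $J$, and they agree with $v$ near $y=0$. By Lemma \ref{l1}(iii) both limits equal $v$. The claim follows by monotonicity.

Finally, choose $h_1<y_1<y_0<y_2<h_2$, where $y_0$ corresponds to $\lambda_c$. Near the heights $y_1$ and $y_2$, the functions $\psi^j$ tend to zero locally uniformly. We have $Q>0$ near $y_1$ and $Q<0$ near $y_2$. Given $R$, (R3) shows that for large $j$
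\[
\psi^j\ge0\ \text{ on }[-R,R]\times\{y_1\},\qquad\psi^j\le0\ \text{ on }[-R,R]\times\{y_2\}.
\]
Hence $X(y_1)-X(y_2)\ge2R$. Since the sequence $\lambda_j$ was arbitrary, (iii) follows.
\end{proof}

\section{Proof of Theorem \ref{th2}}

Let $\lambda=1$, let $\psi$ be given by Lemma \ref{l2}, and set $u=-\psi\ge0$. Extended by zero above the upper wall, $u$ is continuous and subharmonic. Write $t=1-y$ for the depth. Put $k=\frac32$ if $a=\frac12$, and $k=1$ if $a>\frac12$. Then $Q=2a-1+2t$ is comparable to $t^{2k-2}$ in $\Sigma$.

By (R2), the set $\Gamma=\Sigma\cap\partial\{u>0\}$ is a smooth curve on which $|\nabla u|^2=Q$. It has no horizontal tangent, so $u>0$ on $\{y\le a\}$. On a horizontal line of height $y\in(a,1)$, the function $u$ is positive far to the right by \eqref{bc}. It vanishes far to the left by \eqref{bc} and (R3). Thus $\Gamma=\{x=X(y)\}$ with $X$ smooth on $(a,1)$, and $X(a^+)=-\infty$. It remains to study $X$ as $y\uparrow1$.

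\begin{lemma}\label{l5}
There is $c_1>0$ with the following property. If $z$ lies on the upper wall, $r\le\frac12$ and $\sup_{B_r(z)}u\le c_1r^k$, then $u=0$ in $B_{r/2}(z)$.
\end{lemma}

\begin{proof}
Let $M(\rho)=\sup_{B_\rho(z)}u$, and let $\delta=C_0M(\rho)^{1/k}$. If $C_0$ is large, (R3) on discs of radius $\delta/2$ shows that $u$ vanishes at all points of $B_{\rho-\delta}(z)$ of depth at least $\delta$. The mean value inequality on discs of radius $2\delta$ then gives $M(\rho-3\delta)\le M(\rho)/3$. We iterate this, starting from $\rho=r$. The total loss of radius is at most $CM(r)^{1/k}$, which is less than $r/2$ when $c_1$ is small.
\end{proof}

\begin{proof}[Existence of the contact point]
By \eqref{bc} and Lemma \ref{l5}, $u$ vanishes near the upper wall far to the left. So $X$ is bounded below near $y=1$.

For an upper bound, choose $a'$ with $2a-1<a'^2<a^2$. Then choose $\sigma\in(0,a-a')$ with $2a-1+4\sigma/a'<a'^2$. If $x_1$ is large, \eqref{bc} gives $u\ge at-\sigma/4$ in the rectangle $\{|x-x_1|\le1,\ 0\le t\le\frac12\}$. The harmonic function
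\[
\phi=a't+\sigma\big(t^2-(x-x_1)^2\big)
\]
satisfies $\phi\le u$ on the boundary of the rectangle, and $s:=\max(\phi-u)\le\sigma/4$.

Suppose that $s>0$. Each component of $\{u>0\}$ in the rectangle reaches its right side. By the strong maximum principle, $s$ is therefore attained at an interior point $z$ with $u(z)=0$. Since $u\ge\phi-s$, with equality at $z$, we have $z\in\Gamma$ and $|\nabla u(z)|\ge|\nabla\phi(z)|\ge a'$. But $\phi(z)=s$ gives $a't\le2\sigma$ at $z$, so $Q<a'^2$ there. This is a contradiction. Hence $u\ge\phi>0$ on the segment $\{x=x_1,\ 0<t\le\frac12\}$, and $X<x_1$.

Now let $x_-\le x_+$ be the lower and upper limits of $X$ at $1$, and suppose that $x_-<x_+$. The point $z=(\frac12(x_-+x_+),1)$ belongs to the closure of $\{u>0\}$. There are also depths $\delta\to0$ at which $u$ vanishes on a horizontal segment of fixed length centered below $z$. Between this segment and the wall, $u$ is subharmonic and bounded, and it vanishes on both long sides. So $\sup_{B_\delta(z)}u\le Ce^{-c/\delta}$. By Lemma \ref{l5}, $u$ vanishes near $z$, a contradiction.

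Thus $X(1^-)$ exists. After a translation it equals $0$, and we set $P=(0,1)$.
\end{proof}

\begin{proof}[The contact angle]
We first show that $M(r):=\sup_{B_r(P)}u\le Cr^k$ for small $r$. Let $z\in B_{2r}(P)$ have depth at least $r/4$, with $u(z)>0$.

If $\operatorname{dist}(z,\Gamma)\le r/8$, take the largest disc centered at $z$ that lies in $\{u>0\}$. Otherwise, slide the disc $B_{r/8}(z)$ inside $\Sigma$ until it first touches $\Gamma$. Since $\Gamma$ accumulates at $P$, this can be done along a segment of length at most $Cr$. In both cases we obtain a disc in $\{u>0\}$, of radius at most $r/8$, that touches $\Gamma$ at a point where $|\nabla u|=\sqrt Q\le Cr^{k-1}$. The Harnack inequality and the quantitative form of Hopf's lemma give $u(z)\le Cr^k$.

The mean value inequality on discs of radius $r$ now yields
\[
M(r)\le Cr^k+\frac1{2\pi}M(2r).
\]
Since $2^k<2\pi$, iteration gives $M(r)\le Cr^k$.

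Consider $u_r=r^{-k}u(P+r\,\cdot)$. These functions are locally bounded and subharmonic, and they vanish on the wall. So on bounded sets they are at most a constant times the depth. By (R1), subsequences converge locally uniformly to a limit $u_0$. This limit is nonzero by Lemma \ref{l5}, and homogeneous of degree $k$ by (R4). It is harmonic where it is positive, and nondecreasing in $x$. Hence $\{u_0>0\}$ is the sector of opening $\pi/k$ in the lower half plane that is adjacent to the positive horizontal axis.

We look at the horizontal line of depth $1$, which the rescaled interface crosses at $X(1-r)/r$. If $k=1$, then $u_0>0$ on the whole line, so $X(1-r)/r\to-\infty$. If $k=\frac32$, then $u_0>0$ on this line exactly for $x>-1/\sqrt3$. By (R3), $u_r$ vanishes for small $r$ at any given point of the line with $x<-1/\sqrt3$. Therefore $X(1-r)/r\to-1/\sqrt3$. These limits do not depend on the subsequence, and the proof is complete.
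\end{proof}

\end{document}
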